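\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}

\newcommand{\Ga}{\Gamma}\newcommand{\ga}{\gamma}\newcommand{\La}{\Lambda}
\newcommand{\ba}{\backslash}\newcommand{\br}{\mathbb R}
\newcommand{\F}{\mathcal F}\newcommand{\E}{\mathcal E}
\newcommand{\Hc}{\mathcal H}\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}\newcommand{\Oc}{\mathcal O}\newcommand{\V}{\mathcal V}
\newcommand{\fa}{\mathfrak a}\newcommand{\fg}{\mathfrak g}\newcommand{\fu}{\mathfrak u}
\newcommand{\T}{\mathsf T}\newcommand{\su}{\mathsf u}\newcommand{\sw}{\mathsf w}
\newcommand{\se}{\mathsf e}\newcommand{\sv}{\mathsf v}\newcommand{\sx}{\mathsf x}
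\newcommand{\sy}{\mathsf y}
\newcommand{\Ad}{\operatorname{Ad}}\newcommand{\ad}{\operatorname{ad}}
\newcommand{\inte}{\operatorname{int}}\newcommand{\pr}{\operatorname{pr}}
\newcommand{\SL}{\operatorname{SL}}\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ii}{\mathrm i}

\begin{document}

\title[Universality of horospherical actions]{Universality of horospherical actions for Anosov groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected simple real algebraic group of rank at least two, and let $P=MAN$ be a minimal parabolic subgroup. We construct Zariski dense Anosov subgroups $\Ga<G$ for which the $NM$-action on $\Ga\ba G$ is universal: every minimal homeomorphism of the Cantor set is orbit equivalent to a cross-section of an $NM$-minimal set. Consequently, every metrizable Choquet simplex is the base of a face of the cone of $NM$-invariant Radon measures, and the measures in this face are singular to all their non-trivial $A$-translates. Unless the root system of $G$ is of type $A_2$, this happens on an open set of representations, and for a subgroup of every lattice of $G$.
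\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $G$ be a connected non-compact simple real algebraic group and $P=MAN$ a minimal parabolic subgroup. Here $A$ is a maximal real split torus, $N$ is a maximal horospherical subgroup and $M$ is compact. Given a Zariski dense discrete subgroup $\Ga<G$, one wants to know the Radon measures and the closed subsets of $\Ga\ba G$ that are invariant under $N$ or $NM$. For lattices, the ergodic measures and the orbit closures are homogeneous, by the work of Furstenberg \cite{Fu}, Veech \cite{Ve}, Dani \cite{Da} and Ratner \cite{Ra}.

If $G$ has rank one and $\Ga$ is convex cocompact, an ergodic invariant Radon measure is either carried by a closed orbit or proportional to the Burger-Roblin measure (\cite{Bu}, \cite{Ro}, \cite{Wi}). Many geometrically infinite groups still satisfy the following weaker form of rigidity (\cite{Sa}, \cite{LL}):
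\begin{equation}\label{alt}
\begin{gathered}
\text{every ergodic invariant Radon measure is either}\\
\text{carried by a closed orbit or quasi-invariant under $A$.}
\end{gathered}
\end{equation}
Dal'Bo, Farre, Landesberg and Minsky \cite{DFLM} recently built a hyperbolic surface of infinite type whose horocycle flow has a non-trivial minimal set and violates \eqref{alt}.

In higher rank, the role of convex cocompact groups is played by Anosov groups (\cite{La}, \cite{GW}). Let $\F=G/P$, and call two points of $\F$ \emph{antipodal} if they form a pair in the open $G$-orbit $\F^{(2)}\subset\F\times\F$. A Zariski dense discrete subgroup $\Ga<G$ is \emph{Anosov} (with respect to $P$) if it is word hyperbolic and its Gromov boundary embeds equivariantly in $\F$ as a set $\La$ of pairwise antipodal points. Put
$$\E=\{[g]\in\Ga\ba G: gP\in\La\}.$$
Lee and Oh \cite{LO} proved that the $NM$-ergodic, $A$-quasi-invariant Radon measures on $\E$ are the Burger-Roblin measures, and that up to scaling they form a space homeomorphic to $\br^{\rank G-1}$. After the work \cite{LLLO} on products of rank one groups, Choi and Kim \cite{CK} showed that the quasi-invariance is automatic. The measure classification on $\E$ is therefore complete.

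An analogue of Dani's theorem must also account for the complement of $\E$. In rank one, every orbit outside $\E$ is closed. Choi and Kim note that the same holds for products of rank one groups, and that it does not seem to hold in general. We prove that in every simple group of higher rank, horospherical rigidity can fail outside $\E$, and to such an extent that one space $\Ga\ba G$ contains all minimal Cantor systems.

To state this, recall that closed $NM$-invariant sets $Z\subset\Ga\ba G$ correspond to closed $\Ga$-invariant subsets $\tilde Z$ of the space of horospheres $\Hc=G/NM$. A \emph{cross-section} of $Z$ is a compact, relatively open subset of $\tilde Z$ that meets every $\Ga$-orbit in $\tilde Z$. Two points of a cross-section are equivalent if they lie in the same $\Ga$-orbit, that is, if they define the same $NM$-orbit in $Z$. We say that $Z$ \emph{realizes} an equivalence relation on a compact space $X$ if some homeomorphism from $X$ onto a cross-section identifies the two relations.

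\begin{Def}\label{univ}
An Anosov subgroup $\Ga<G$ is \emph{universal} if the tail equivalence relation of every Bratteli diagram (see section \ref{s:brat}) is realized by a closed $NM$-invariant set $Z\subset\Ga\ba G$ such that
$$Z\cap\E=\emptyset\quad\text{and}\quad Za\cap Z=\emptyset\ \text{ for all } a\in A-\{e\}.$$
\end{Def}

\begin{theorem}[Universality]\label{main}
Every connected simple real algebraic group of rank at least two contains a Zariski dense free Anosov subgroup that is universal.
\end{theorem}

\begin{cor}\label{maincor}
Let $\Ga<G$ be universal.
\begin{enumerate}
\item The orbit relation of any minimal homeomorphism of the Cantor set is realized by an $NM$-minimal subset of $\Ga\ba G$.
\item For any non-empty metrizable Choquet simplex, there is an $NM$-minimal set whose cone of $NM$-invariant Radon measures has a base affinely homeomorphic to that simplex. These measures vanish on every $NM$-orbit and are singular to all their non-trivial $A$-translates.
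\end{enumerate}
In particular, \eqref{alt} fails both for $NM$ and for $N$.
\end{cor}

Thus every compact metrizable space embeds in the space of $NM$-ergodic Radon measures on $\Ga\ba G$, although the ergodic measures on $\E$ form a finite dimensional family. Moreover, \eqref{alt} holds for all Zariski dense Anosov subgroups of a simple group $G$ if and only if $G$ has rank one.

For all root systems but one, we show that universality survives perturbation and occurs among thin subgroups of lattices:

\begin{theorem}[Stability]\label{stable}
Suppose that $\rank G\ge2$ and that the restricted root system of $G$ is not of type $A_2$.
\begin{enumerate}
\item For some free group $F_m$, there is a non-empty open subset of $\operatorname{Hom}(F_m,G)$ consisting of isomorphisms onto Zariski dense universal Anosov subgroups.
\item Every lattice of $G$ contains a Zariski dense universal Anosov subgroup.
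\end{enumerate}
\end{theorem}

For instance, $\operatorname{Sp}_4(\mathbb Z)$ and $\SL_n(\mathbb Z)$, $n\ge4$, have such subgroups. In type $A_2$, which includes $\SL_3(\br)$, our examples depend on an exact coincidence, and we do not know whether Theorem \ref{stable} holds there.

\subsection*{Discussion on the proofs}
For $G=\SL_3(\br)$, a point of $\F$ is a pointed line in the projective plane. We study horospheres based at a line $\ell$ whose marked point $x$ belongs to the limit set, where $\ell$ is not the limit line at $x$. Their orbits can return to a compact set along long words only if three limit points are collinear. For general $G$, collinearity is replaced by the notion of an \emph{aligned triple}, which depends on a simple root $\alpha$ (Proposition \ref{return}). The absence of aligned triples is a form of the hyperconvexity studied in \cite{La} and \cite{PSW}.

We build a free group with two special generators $p,q$ such that, along positive words, alignment occurs only at vertices of the Cayley tree where an edge labeled $p$ and an edge labeled $q$ arrive together. Given two closed orbits, we attach one below each edge. If the alignment and the Iwasawa cocycles can be matched to arbitrary precision, we obtain a closed orbit that imitates the union of the two on a large compact set and makes no other visit to that set (Proposition \ref{glue}). Iterating this gluing embeds any Bratteli diagram. The iteration follows the classical construction of Glimm \cite{Gl} and Effros \cite{Ef}. The additional control of all visits is what makes the resulting set closed and its invariant measures locally finite.

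The main difficulty is the matching. For Theorem \ref{stable}, we make the limit set so thick in the direction of a neighboring root $\beta$ that the alignment equation is stably solvable, while keeping all unwanted triples non-aligned. The stable solvability comes from a covering property like those behind the blenders of Bonatti and D\'iaz \cite{BD} and the recurrent compact sets of Moreira and Yoccoz \cite{MY}. In type $A_2$, this construction creates unwanted aligned triples. There we use instead one exact alignment and two generators whose Jordan projections are irrational multiples of each other.

\medskip
\noindent{\bf Organization:} Section 2 relates returns of horospheres to aligned triples. In section 3, we define junctions and prove the gluing property. In section 4, we deduce that a group with a junction is universal, and prove Corollary \ref{maincor}. Section 5 contains three lemmas used in both constructions. Theorem \ref{stable} is proved in section 6, and the proof of Theorem \ref{main} is completed in section 7.

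\section{Aligned triples and returns of horospheres}
From now on $\rank G\ge2$. Let $\fg$ and $\fa$ be the Lie algebras of $G$ and $A$, and let $\fa^+$ be the closed Weyl chamber for which $\log N$ is the sum of the positive root spaces. Fix a maximal compact subgroup $K$ with $G=K(\exp\fa^+)K$. We write $\mu$ and $\lambda$ for the Cartan and Jordan projections, $\Pi$ for the set of simple roots, $w_0$ for the longest Weyl element, $\ii=-w_0$ for the opposition involution, and $N^-$ for the horospherical subgroup opposite to $N$.

Points of $\F$ will be called flags. We give $\F$ a $K$-invariant Riemannian metric, and $B(\xi,r)$ denotes a closed ball. Put $e^+=P$, $e^-=w_0P$ and $g^\pm=ge^\pm$. The flags antipodal to $e^-$ form the cell $N^-e^+$, and those antipodal to $e^+$ form the cell $Ne^-$. The Iwasawa cocycle $\sigma:G\times\F\to\fa$ is given by $gk\in K\exp(\sigma(g,k^+))N$ for $k\in K$. The map $gNM\mapsto(g^+,\sigma(g,e^+))$ identifies $\Hc$ with $\F\times\fa$. In these coordinates $g(\xi,v)=(g\xi,v+\sigma(g,\xi))$, and $A$ acts on the right by translating $v$.

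\subsection*{Panels}
For $\omega\in\Pi$, let $w_\omega\in K$ represent the reflection in $\omega$. Let $P_\omega=P\cup Pw_\omega P$, let $U_\omega$ be the unipotent radical of $P_\omega$, and let $N_\omega=\exp(\fg_\omega+\fg_{2\omega})$. Then $N=U_\omega N_\omega$. The opposite groups are denoted by $U^-_\omega$ and $N_\omega^-$. An \emph{$\omega$-panel} is a fiber of $\F\to G/P_\omega$. The $\omega$-panel of $e^+$ is
$$\{e^+\}\sqcup N_\omega w_\omega e^+=N_\omega^-e^+\sqcup\{w_\omega e^+\}.$$
The group $U_\omega$ fixes it pointwise, and $N_\omega$ acts simply transitively on the complement of $e^+$ in it.

Fix $\alpha\in\Pi$, to be specified in sections 6 and 7. For $(\xi,\eta)\in\F^{(2)}$ and $v\in\fa$, choose $g\in G$ with $g^+=\xi$, $g^-=\eta$ and $\sigma(g,e^+)=v$. It is unique modulo $M$, so we may set
$$\pi_\xi(\eta)=gw_\alpha e^+\in\F,\qquad[\xi,\eta,v]=gw_\alpha NM\in\Hc .$$
Both are continuous in their arguments. The flag of $[\xi,\eta,v]$ is $\pi_\xi(\eta)$. It lies in the $\alpha$-panel of $\xi$ and differs from $\xi$.

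\begin{Def}
Let $\eta$ and $\eta'$ be antipodal to $\xi$. The triple $(\xi;\eta,\eta')$ is \emph{aligned} if $\pi_\xi(\eta)=\pi_\xi(\eta')$.
\end{Def}

\begin{lemma}\label{panel}
Let $\eta,\eta'$ be antipodal to $\xi$, and let $h\in G$.
\begin{enumerate}
\item For $n\in N$, the triple $(e^+;ne^-,e^-)$ is aligned if and only if $n\in U_\alpha$.
\item $(\xi;\eta,\eta')$ is aligned if and only if $\pi_\xi(\eta)$ is not antipodal to $\eta'$.
\item $h[\xi,\eta,v]=[h\xi,h\eta,v+\sigma(h,\xi)]$. If $(\xi;\eta,\eta')$ is aligned, then $[\xi,\eta,v]=[\xi,\eta',v]$.
\item There is a continuous function $\varrho:\F^{(2)}\to\fa$ such that
$$\sigma(h,\pi_\xi(\eta))=w_\alpha\sigma(h,\xi)+\varrho(h\xi,h\eta)-\varrho(\xi,\eta).$$
\end{enumerate}
\end{lemma}
\begin{proof}
(1) follows from $\pi_{e^+}(ne^-)=nw_\alpha e^+$. For (2), we may assume that $(\xi,\eta')=(e^+,e^-)$. The only flag in the $\alpha$-panel of $e^+$ that is not antipodal to $e^-$ is then $w_\alpha e^+=\pi_{e^+}(e^-)$. The first claim in (3) is the cocycle identity. The second follows from (1), since $w_\alpha$ normalizes $U_\alpha$. For (4), the expression $\sigma(gw_\alpha,e^+)-w_\alpha\sigma(g,e^+)$ depends only on $gMA$. Call it $\varrho(g^+,g^-)$ and apply the cocycle identity.
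\end{proof}

\subsection*{Free Anosov groups}
Let $\Ga$ be a free group with a finite basis $S^+$, and let $S=S^+\cup(S^+)^{-1}$. We regard elements of $\Ga$ and of $\partial\Ga$ as finite and infinite reduced words. We use the following facts (\cite{KLP1}, \cite{KLP2}, \cite{BPS}). A homomorphism $\Ga\to G$ is an isomorphism onto an Anosov subgroup if and only if, for some $c>0$,
\begin{equation}\label{gap}
\omega(\mu(\ga))\ge c|\ga|-c^{-1}\quad\text{for all $\ga\in\Ga$ and $\omega\in\Pi$.}
\end{equation}
In that case we identify $\partial\Ga$ with $\La$. If $\ga_n=k_n\exp(\mu(\ga_n))l_n$, with $k_n,l_n\in K$, tends to $x\in\partial\Ga$, then $k_n^+\to x$. Each cyclically reduced word $\ga\ne e$ is loxodromic, and its attracting and repelling flags are the infinite words $\ga^{\infty}$ and $\ga^{-\infty}$.

In the rest of this section, $\Ga$ is a free Anosov group.

\begin{lemma}\label{ns}
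Suppose that $\ga_n\to x$ and $\ga_n^{-1}\to y$ with $x,y\in\La$, and that $\xi_n$ stays in a compact set of flags antipodal to $y$. Then
$$\ga_n\xi_n\to x\quad\text{and}\quad\sigma(\ga_n,\xi_n)=\mu(\ga_n)+O(1).$$
Moreover, $\sigma(\ga,z)-\mu(\ga)$ is uniformly bounded over all $\ga\in\Ga$ and $z\in\La$ for which the concatenation $\ga z$ is reduced.
\end{lemma}
\begin{proof}
With $k_n,l_n$ as above, $l_n^{-1}e^-\to y$. Hence $l_n\xi_n=\nu_ne^+$ for large $n$, with $\nu_n\in N^-$ bounded. The conjugate of $\nu_n$ by $\exp\mu(\ga_n)$ tends to $e$, which gives both displayed claims. The last claim follows by compactness, since $\ga^{-1}$ and $z$ begin with different letters.
\end{proof}

Let $Y$ be the set of flags outside $\La$ that lie in the $\alpha$-panel of a point of $\La$. Antipodal flags never share a panel, because $\rank G\ge2$. So that point of $\La$ is unique, and it depends continuously on the flag. For $d\in Y\times\fa\subset\Hc$, we denote it by $x(d)$. If $x\neq y$ are in $\La$, then $d=[x,y,v]$ belongs to $Y\times\fa$ and $x(d)=x$.

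\begin{prop}[Returns force alignment]\label{return}
Let $d_n\to d$ in $Y\times\fa$. Suppose that $\ga_n\to\infty$ in $\Ga$ and that $\ga_n^{-1}d_n$ is bounded in $\Hc$. Write
$$\ga_n=c_nb_n,\qquad x(d_n)=c_nx_n,$$
where $c_n$ is the longest common prefix of $\ga_n$ and $x(d_n)$. Then $|c_n|,|b_n|\to\infty$. Every limit point $(x;y,z)$ of $(x_n;c_n^{-1},b_n)$ is an aligned triple whose points have distinct first letters.
\end{prop}
\begin{proof}
Let $\xi_n$ be the flag of $d_n$. By hypothesis, $\sigma(\ga_n^{-1},\xi_n)$ is bounded. Let $\varpi$ be the fundamental weight of a simple root other than $\alpha$. It extends to a homomorphism $P_\alpha\to\br$, so $\varpi\circ\sigma(g,\cdot)$ is constant on $\alpha$-panels. By Lemma \ref{ns},
\begin{align*}
\varpi(\sigma(\ga_n^{-1},\xi_n))&=\varpi\big(\sigma(b_n^{-1},x_n)-\sigma(c_n,x_n)\big)\\
&=\varpi(\mu(b_n^{-1}))-\varpi(\mu(c_n))+O(1).
\end{align*}
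As $G$ is simple, $\varpi$ is positive on $\fa^+-\{0\}$. Since $|c_n|+|b_n|\to\infty$, \eqref{gap} shows that both lengths tend to infinity. The words $x_n,c_n^{-1},b_n$ have distinct first letters, and so do their limits. Pass to a subsequence converging to $(x;y,z)$.

The group $G$ is transitive on pairs of distinct flags in a common $\alpha$-panel. Hence $(x(d_n),\xi_n)=g_n(e^+,w_\alpha e^+)$ for a convergent sequence $g_n$. With $\eta_n=g_n^-$, we have $\xi_n=\pi_{x(d_n)}(\eta_n)$, and $\lim\eta_n$ is antipodal to $x(d)=\lim c_n$. By Lemma \ref{ns}, $c_n^{-1}\eta_n\to y$. Therefore $c_n^{-1}\xi_n\to\pi_x(y)$, and Lemma \ref{panel}(4) gives
$$\sigma(c_n^{-1},\xi_n)=-w_\alpha\mu(c_n)+O(1).$$
If $(x;y,z)$ were not aligned, then $\pi_x(y)$ would be antipodal to $z$, and Lemma \ref{ns} would give $\sigma(b_n^{-1},c_n^{-1}\xi_n)=\mu(b_n^{-1})+O(1)$. Adding the two estimates and using $\alpha\circ w_\alpha=-\alpha$, we would get
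$$\alpha(\sigma(\ga_n^{-1},\xi_n))=\alpha(\mu(b_n^{-1}))+\alpha(\mu(c_n))+O(1)\to\infty,$$
a contradiction.
\end{proof}

\section{Junctions and gluing of closed orbits}
Let $\Ga$ be a free Anosov group. Let $\T\subset S^+$ have at least two elements, and let $p\neq q$ belong to $S^+-\T$. A \emph{$\T$-word} is a finite word in the letters of $\T$, without inverses. Let $\Sigma\subset\La$ be the set of infinite words in these letters, and let $\La'\subset\La$ be the boundary of the subgroup generated by $\T\cup\{p,q\}$.

Call a point $[x,y,v]$ \emph{basic} if $x\in\Sigma$ and $y\in\La'$ begins with a letter of $\T^{-1}$. Let $\D\subset\Hc$ be the union of the $\Ga$-orbits of the basic points. It contains $[x,y,v]$ whenever $x\ne y$ are in $\La'$ and a tail of $x$ belongs to $\Sigma$.

\begin{Def}\label{junction}
We call $(\T,p,q)$ a \emph{junction} for $\Ga$ if the following two conditions hold.
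\begin{itemize}
\item[(J1)] Let $(x;y,z)$ be an aligned triple in $\La$ with distinct first letters. Suppose that $x$ begins with a letter of $\T\cup\{p,q\}$ and $y$ begins with the inverse of such a letter. Then the first letters of $y$ and $z$ are $p^{-1}$ and $q^{-1}$, in some order.
\item[(J2)] For any basic points $d_i=[x_i,y_i,v_i]$, $i=1,2$, there are $\T$-words $\su_{i,n}\to x_i$ and points $x^{(n)}\in\Sigma$ such that
$$\su_{2,n}\,q\,p^{-1}\su_{1,n}^{-1}\,[\su_{1,n}\,p\,x^{(n)},y_1,v_1]\to d_2\quad\text{as }n\to\infty.$$
\end{itemize}
\end{Def}

In this section and the next, we assume that $(\T,p,q)$ is a junction.

\begin{lemma}\label{proper}
Let $d_n\to d$ in $Y\times\fa$ with $x(d_n)\in\Sigma$. If $\ga_n^{-1}d_n$ is bounded, then so is $\ga_n$. In particular, for $d\in\D$ the orbit map $\ga\mapsto\ga d$ is proper and injective.
\end{lemma}
\begin{proof}
Otherwise Proposition \ref{return}, applied to a subsequence, gives an aligned triple $(x;y,z)$ with distinct first letters such that $x$ begins in $\T$ and $y$ begins in $\T^{-1}$. This contradicts (J1). Properness is the case of a constant sequence, and injectivity follows because $\Ga$ is torsion-free.
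\end{proof}

\begin{prop}[Gluing]\label{glue}
Let $d_1,\dots,d_j\in\D$, not necessarily distinct, and let $O_i$ be an open neighborhood of $d_i$ in $\Hc$. Let $\mathcal C$ be a finite family of compact subsets of $\Hc$, and let $x'\in\Sigma$. Then there are $d\in\D$ and distinct $\ga_1,\dots,\ga_j\in\Ga$ such that
\begin{enumerate}
\item $\ga_id\in O_i$ for all $i$;
\item if $\ga d\in C$ with $\ga\in\Ga$ and $C\in\mathcal C$, then $\ga=h\ga_i$ for some $i$ and some $h\in\Ga$ with $hd_i\in C$;
\item $x(d)\in\Ga x'$.
\end{enumerate}
\end{prop}
\begin{proof}
The statement is unaffected when $d_i$ and $O_i$ are translated by an element of $\Ga$. So we may assume that the points to be glued are basic.

\noindent\textbf{Step 1: $j=1$.} Let $d_1=[x_1,y_1,v_1]$, and let $\su_n$ be the prefix of $x_1$ of length $n$. Then $d^{(n)}=[\su_nx',y_1,v_1]\to d_1$. We claim that $d=d^{(n)}$ and $\ga_1=e$ work for large $n$. If (2) failed for infinitely many $n$, then by Lemma \ref{proper} the offending $\ga$ and $C$ would be constant along a subsequence. In the limit $\ga d_1\in C$, so $\ga$ would not violate (2).

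\noindent\textbf{Step 2: $j=2$, without (3).} With the notation of (J2), put
$$d^{(n)}=[\su_{1,n}px^{(n)},y_1,v_1]\in\D,\qquad\theta_n=\su_{1,n}pq^{-1}\su_{2,n}^{-1}.$$
Then $d^{(n)}\to d_1$, $\theta_n^{-1}d^{(n)}\to d_2$ and $\theta_n\to\infty$. Suppose that, along a subsequence, $h_n^{-1}d^{(n)}$ is bounded while both $h_n$ and $\theta_n^{-1}h_n$ tend to infinity in $\Ga$.

The word $x(d^{(n)})=\su_{1,n}px^{(n)}$ contains $p$ once, and its other letters are in $\T$. By Proposition \ref{return} and (J1), for large $n$ its longest common prefix with $h_n$ is $\su_{1,n}p$, and $(\su_{1,n}p)^{-1}h_n$ begins with $q^{-1}$. The same argument applies to $\theta_n^{-1}d^{(n)}$ and $\theta_n^{-1}h_n$. As $x(\theta_n^{-1}d^{(n)})=\su_{2,n}qx^{(n)}$, it shows that $(\su_{2,n}q)^{-1}\theta_n^{-1}h_n$ begins with $p^{-1}$. This is a contradiction, because
$$(\su_{2,n}q)^{-1}\theta_n^{-1}h_n=(\su_{1,n}p)^{-1}h_n .$$
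So whenever $h_n^{-1}d^{(n)}$ is bounded, either $h_n$ or $\theta_n^{-1}h_n$ is constant along a subsequence. As in Step 1, it follows that $d=d^{(n)}$, $\ga_1=e$ and $\ga_2=\theta_n^{-1}$ satisfy (1) and (2) for large $n$. Note that $\ga_2\ga_1^{-1}$ can be taken arbitrarily long.

\noindent\textbf{Step 3: the general case.} By induction, choose $d'$ and $\ga_1',\dots,\ga'_{j-1}$ satisfying (1) and (2) for $d_1,\dots,d_{j-1}$. Apply Step 2 to $d'$ and $d_j$, with the neighborhoods $\bigcap_{i<j}\ga_i'^{-1}O_i$ and $O_j$. This gives a point $d$ and two elements $h_1,h_2$. The elements $\ga_i=\ga_i'h_1$ for $i<j$ and $\ga_j=h_2$ satisfy (1) and (2), and they are distinct if $h_2h_1^{-1}$ is long enough. Finally, apply Step 1 to $d$ and the neighborhood $\bigcap_i\ga_i^{-1}O_i$ to obtain (3) as well.
\end{proof}

\section{Realization of Bratteli diagrams}\label{s:brat}
A \emph{Bratteli diagram} consists of non-empty finite sets of vertices $V_n$, $n\ge0$, with $V_0=\{\mathsf o\}$, and finite sets of edges $E_n$, $n\ge1$, with surjective source and range maps $\mathsf s:E_n\to V_{n-1}$ and $\mathsf r:E_n\to V_n$. Let $X_\sv$ be the compact space of infinite paths starting at a vertex $\sv$. Two paths in $X_{\mathsf o}$ are \emph{tail equivalent} if they agree from some level on.

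\begin{theorem}\label{crit}
A free Anosov group with a junction is universal.
\end{theorem}
\begin{proof}
Fix a Bratteli diagram, a metric on $\Hc$ and a point $d_{\mathsf o}\in\D$. By Lemma \ref{proper}, $d_{\mathsf o}$ has a compact neighborhood $C_0$ that contains no other point of $\Ga d_{\mathsf o}$. We take $C_0$ disjoint from $\La\times\fa$. Choose compact sets $C_0\subset C_1\subset\cdots$ whose interiors cover $\Hc$.

We construct points $d_\sv\in\D$, compact neighborhoods $O_\sv$ of $d_\sv$, and elements $g_\se\in\Ga$, indexed by the vertices and edges. We start with a small $O_{\mathsf o}\subset\inte C_0$. The set
$$F_n=\{(h,\sv)\in\Ga\times V_n: hd_\sv\in C_n\}$$
will be finite by Lemma \ref{proper}, and we require the following.
\begin{enumerate}
\item[(a)] The sets $g_\se O_{\mathsf r(\se)}$, $\se\in E_n$, are pairwise disjoint, and $g_\se O_{\mathsf r(\se)}\subset O_{\mathsf s(\se)}$.
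\item[(b)] If $\sv\in V_n$, $m<n$ and $\ga d_\sv\in C_m$, then $\ga=hg_\se$ for an edge $\se$ with $\mathsf r(\se)=\sv$ and an element $h$ with $hd_{\mathsf s(\se)}\in C_m$.
\item[(c)] The sets $hO_\sv$, $(h,\sv)\in F_n$, have diameter at most $2^{-n}$ and pairwise disjoint projections to $\F$.
\end{enumerate}
Suppose that level $n-1$ is done. Since $\Sigma$ is uncountable, we can choose points $x'_\sv\in\Sigma$, $\sv\in V_n$, that have trivial stabilizers and lie in distinct $\Ga$-orbits. For each $\sv\in V_n$, apply Proposition \ref{glue} to the points $d_{\mathsf s(\se)}$ indexed by the edges with $\mathsf r(\se)=\sv$, the neighborhoods $\inte O_{\mathsf s(\se)}$, the compact sets $C_0,\dots,C_{n-1}$, and $x'_\sv$. This gives $d_\sv$ and elements $g_\se$ satisfying (b). The points $x(\ga d_\sv)$, $(\ga,\sv)\in\Ga\times V_n$, are distinct, hence so are the flags of the points $\ga d_\sv$. Therefore (a) and (c) hold for sufficiently small $O_\sv$.

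For a finite path $\sy=\se_{m+1}\cdots\se_n$, put $g_\sy=g_{\se_{m+1}}\cdots g_{\se_n}$. If $\sy$ goes from $\mathsf o$ to $\sv\in V_n$, then $(g_\sy,\sv)\in F_n$. Hence, as $\sy$ runs over the initial segments of an infinite path $\sx$, the nested compact sets $g_\sy O_{\mathsf r(\sy)}$ shrink to a point $\Phi(\sx)$. This also holds for paths starting at any other vertex, and
\begin{equation}\label{equiv}
\Phi(\sy\sx)=g_\sy\Phi(\sx).
\end{equation}
By (a), $\Phi$ maps $X_\sv$ homeomorphically onto a compact set $Z_\sv\subset O_\sv$. Let $\tilde Z=\Ga Z_{\mathsf o}$. It contains every $Z_\sv$.

Let $\sx\in X_{\mathsf o}$ and suppose that $\ga\Phi(\sx)\in\inte C_m$. Write $\sx=\sy\sx'$, where $\sy$ has length $n>m$ and is so long that $\ga g_\sy d_{\mathsf r(\sy)}\in C_m$. Applying (b) $n-m$ times, we find $(h,\sv)\in F_m$ and a path $\sy'$ from $\sv$ to $\mathsf r(\sy)$ with $\ga g_\sy=hg_{\sy'}$. Thus
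\begin{equation}\label{key}
\ga\Phi(\sy\sx')=h\Phi(\sy'\sx').
\end{equation}
It follows that
\begin{equation}\label{local}
\tilde Z\cap\inte C_m=\Big(\bigcup_{(h,\sv)\in F_m}hZ_\sv\Big)\cap\inte C_m .
\end{equation}
So $\tilde Z$ is closed. Let $Z\subset\Ga\ba G$ be the corresponding $NM$-invariant set. It is disjoint from $\E$ by the choice of $C_0$.

Since $F_0=\{(e,\mathsf o)\}$, \eqref{local} shows that $Z_{\mathsf o}$ is open in $\tilde Z$, and hence is a cross-section. By \eqref{equiv} and by \eqref{key} with $m=0$, two paths in $X_{\mathsf o}$ are tail equivalent exactly when their images lie in one $\Ga$-orbit.

Finally, by \eqref{local} and (c), two distinct points of $\tilde Z$ lie, for large $m$, in two different sets $hO_\sv$ with $(h,\sv)\in F_m$. So they have different flags. Right translation by $a\in A-\{e\}$ moves every point of $\Hc$ without changing its flag. Hence $Za\cap Z=\emptyset$.
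\end{proof}

\noindent{\bf Proof of Corollary \ref{maincor}.}
By a theorem of Giordano, Putnam and Skau \cite{GPS}, the orbit relation of a minimal homeomorphism of the Cantor set is carried by a homeomorphism to the tail relation of a Bratteli diagram. Let $Z$ realize it as in Definition \ref{univ}, with cross-section $C$. Every $\Ga$-orbit in $\tilde Z$ meets $C$ in a dense subset of $C$. So $Z$ is minimal, proving (1).

As $NM$ is unimodular, $NM$-invariant Radon measures on $Z$ correspond to $\Ga$-invariant Radon measures on $\tilde Z$. The translates of the compact open set $C$ cover $\tilde Z$. So restriction to $C$ identifies the latter measures with the finite measures invariant under the given homeomorphism. Both identifications are affine homeomorphisms for the weak topologies. By Downarowicz \cite{Do}, every non-empty metrizable Choquet simplex is affinely homeomorphic to the set of invariant probability measures of a minimal homeomorphism of the Cantor set. Such measures have no atoms, and $Za\cap Z=\emptyset$ for $a\neq e$. This proves (2).

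The set $Z$ contains no closed $NM$-orbit, and hence no closed $N$-orbit, as $M$ is compact. So the $NM$-ergodic and the $N$-ergodic components of these measures violate \eqref{alt}. \qed

\section{Ping-pong, Zariski density and matching of cocycles}

\begin{lemma}\label{pp}
Consider a homomorphism from the free group on $S^+$ to $G$. Suppose that there are closed balls $Q_s\subset\F$ and elements $g_s\in G$, $s\in S$, such that, whenever $s'\ne s^{-1}$, the element $g_s^{-1}sg_{s'}$ maps $Q_{s'}$ into $Q_s$ with derivative of norm at most $1/2$. Then the homomorphism is an isomorphism onto an Anosov subgroup, and every point of $\La$ beginning with $s$ lies in $g_sQ_s$.
\end{lemma}
\begin{proof}
Let $\ga=s_1\cdots s_n$ be reduced and let $s'\ne s_n^{-1}$. Then $\ga$ maps $g_{s'}Q_{s'}$ into $g_{s_1}Q_{s_1}$ with derivative $O(2^{-n})$. Write $\ga=k\exp(\mu(\ga))l$ with $k,l\in K$. The set $lg_{s'}Q_{s'}$ contains a ball of fixed radius, so it meets a fixed compact subset of the open dense cell $N^-e^+$. In exponential coordinates on this cell, $\exp\mu(\ga)$ is a linear contraction of norm $\max_{\omega\in\Pi}e^{-\omega(\mu(\ga))}$. This proves \eqref{gap}.

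Let $\ga_n$ be the prefixes of a point $x\in\La$ beginning with $s$. Pass to a subsequence along which $\ga_n^{-1}\to y$, and let $s'$ differ from the first letter of $y$. Choose $\xi\in g_{s'}Q_{s'}$ antipodal to $y$. Then $\ga_n\xi\in g_sQ_s$ for large $n$, and $\ga_n\xi\to x$ by Lemma \ref{ns}.
\end{proof}

\begin{lemma}\label{zd}
Let $H\in\fa^+-\{0\}$ and $k\ge(\dim G)^2$. Any non-empty open sets $\V_j,\V_j'\subset G$, $1\le j\le k$, can be shrunk so that the following holds for all large $R$: if elements $s_j\in\V_j\exp(RH)\V'_j$ generate an infinite group, then this group is Zariski dense.
\end{lemma}
\begin{proof}
The linear span $\mathcal A$ of $\Ad(G)$ is a simple algebra, because $\fg$ is irreducible. After normalization, $\Ad(\exp RH)$ converges as $R\to\infty$ to some $J\in\mathcal A-\{0\}$. By analyticity, the operators $\Ad(g)J\Ad(g')$ with $(g,g')\in\V_j\times\V_j'$ span the two-sided ideal generated by $J$, which is $\mathcal A$. As $k\ge\dim\mathcal A$, we can choose one such operator for each $j$ so that together they span $\mathcal A$. Shrink the open sets around these choices. For large $R$, the operators $\Ad(s_j)$ then span $\mathcal A$. So the Lie algebra of the Zariski closure of the group is a non-zero ideal of $\fg$.
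\end{proof}

By a theorem of Benoist (\cite{Be}, see also \cite[Thm. 7.4]{BQ}), the Jordan projections of the loxodromic elements of a Zariski dense subsemigroup of a connected semisimple real algebraic group generate a dense subgroup of $\fa$. This will supply the hypothesis of the next lemma.

\begin{lemma}\label{match}
Let $\Ga$ be a free Anosov group and $t\in\T\subset S^+$. Suppose that the Jordan projections of the $\T$-words generate a dense subgroup of $\fa$. Let $\su_1,\su_2$ be $\T$-words, let $\xi_1,\xi_2$ be antipodal to $t^{-\infty}$, and let $v\in\fa$ and $\varepsilon>0$. Then there are $\T$-words $\sw_1,\sw_2$ such that, for any sequences $\xi_{i,n}\to\xi_i$,
$$\lim_{n\to\infty}\big\|\sigma(\su_2t^n\sw_2t^n,\xi_{2,n})-\sigma(\su_1t^n\sw_1t^n,\xi_{1,n})-v\big\|<\varepsilon .$$
\end{lemma}
\begin{proof}
Write $t=\varphi\hat t\varphi^{-1}$ with $\hat t\in M\exp\lambda(t)$. If $\xi=\varphi\nu e^+$ with $\nu\in N^-$, then
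$$\sigma(t^n,\xi)-n\lambda(t)=\sigma(\varphi\hat t^n\nu\hat t^{-n},e^+)-\sigma(\varphi\nu,e^+).$$
So the left side converges, locally uniformly on the flags antipodal to $t^{-\infty}$, to a continuous function $\kappa(\xi)$. For a $\T$-word $\sw$, put $\tau(\sw)=\sigma(\sw,t^\infty)+\kappa(\sw t^\infty)$. The cocycle identity gives
$$\sigma(\su_it^n\sw t^n,\xi_{i,n})=2n\lambda(t)+\kappa(\xi_i)+\tau(\sw)+\sigma(\su_i,t^\infty)+o(1).$$
It thus suffices to show that the closure $\mathsf E$ of the set of differences $\tau(\sw)-\tau(\sw')$ is $\fa$. The cocycle identity also gives
$$\tau(\sw t^n\sw')=\tau(\sw)+\tau(\sw')+n\lambda(t)+o(1),$$
so $\mathsf E$ is a closed subgroup. It contains $\lambda(\sw)$ for every non-empty $\T$-word $\sw$, because $\tau(\sw^{n+1})-\tau(\sw^n)\to\sigma(\sw,\sw^\infty)=\lambda(\sw)$. Hence $\mathsf E=\fa$.
\end{proof}

\section{Stable junctions via a covering property}
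In this section, the restricted root system of $G$ is not of type $A_2$. Choose adjacent simple roots $\alpha,\beta$ with
$$\|\alpha\|\ge\|\beta\|\quad\text{and}\quad\beta\ne\ii\alpha .$$
This is possible since $\ii$ exchanges two adjacent nodes only at the middle of a diagram of type $A_{2n}$. Note that $\alpha+\beta$ is a root, $2\alpha$ is not a root, and $\langle\alpha,\alpha+\beta\rangle>0$. Let $H_0\in\fa^+$ satisfy $\beta(H_0)=0$ and $\omega(H_0)=1$ for all other simple roots $\omega$. Put $a_T=\exp(TH_0)$.

\begin{theorem}\label{open}
There are $k\ge2$ and non-empty open sets $\V_j,\V_j'\subset G$, $1\le j\le k+2$, such that the following holds for all large $R$. Any elements $t_j\in\V_ja_R\V_j'$ form a basis of a Zariski dense free Anosov group, for which $(\{t_1,\dots,t_k\},t_{k+1},t_{k+2})$ is a junction.
\end{theorem}

\noindent{\bf Proof of Theorem \ref{stable} using Theorem \ref{open}.}
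Part (1) follows from Theorem \ref{crit}. Let $\Delta<G$ be a lattice. By the Howe-Moore theorem \cite{HM}, the flow $a_R$ on $\Delta\ba G$ is mixing. So for all large $R$ and all $j$, the set $\Delta\V_ja_R$ meets $\Delta(\V_j')^{-1}$. This means that $\V_ja_R\V'_j$ meets $\Delta$, and (2) follows. \qed

\medskip
The rest of this section is the proof of Theorem \ref{open}. The covering property will require a large number $k$ of generators. We place their attracting and repelling flags far apart along the singular flow $a_T$, so that the ping-pong estimates do not depend on $k$.

\subsection*{Three model flags}
The element $a_T$ centralizes $N_\beta$ and $N^-_\beta$. As $T\to+\infty$, the limits
$$\xi^\uparrow=\lim a_T\xi\in N_\beta^-e^+\quad\text{and}\quad\eta^\downarrow=\lim a_{-T}\eta\in N_\beta e^-$$
exist, locally uniformly for $\xi\in N^-e^+$ and $\eta\in Ne^-$. We have $\xi\in U_\beta^-\xi^\uparrow$ and $\eta\in U_\beta\eta^\downarrow$, while $U_\beta$ fixes $\xi^\uparrow$ and $U^-_\beta$ fixes $\eta^\downarrow$. Therefore
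\begin{equation}\label{feet}
(\xi,\eta^\downarrow)\in\F^{(2)}\iff(\xi^\uparrow,\eta^\downarrow)\in\F^{(2)}\iff(\xi^\uparrow,\eta)\in\F^{(2)}.
\end{equation}

\begin{lemma}\label{shapes}
There are $\bar u\in U_\beta^-$, $u\in U_\beta-U_\alpha$ and $u'\in U_\alpha$ such that the flags
$$f_1=\bar ue^+,\qquad f_2=ue^-,\qquad f_3=u'e^-$$
are antipodal to both $e^+$ and $e^-$, and
\begin{enumerate}
\item each of $\bar ue^+$ and $\bar u^{-1}e^+$ is antipodal to both $e^+$ and $w_\alpha e^+$;
\item if $u'=\tilde un$ with $\tilde u\in U_\beta$ and $n\in N_\beta$, then $\log\tilde u$ has a non-zero component in $\fg_{\alpha+\beta}$;
\item $f_3^\downarrow$ is antipodal to $f_2^\uparrow$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first show that for each $\omega\in\Pi$, the set $U_\omega e^-$ contains a flag antipodal to $e^-$. The set $w_\omega U_\omega e^-$ is the Bruhat cell $Nw_\omega w_0e^+$. Every reduced expression of $w_\omega w_0$ contains $w_\omega$. Otherwise $w_\omega w_0$ would fix the fundamental weight $\varpi$ of $\omega$, and $w_\omega\varpi=w_0\varpi$ would be antidominant. But $w_\omega\varpi$ pairs positively with any simple root adjacent to $\omega$. Hence the closure of the cell contains $w_\omega e^+$ \cite{BT}. So $e^+$ lies in the closure of $U_\omega e^-$, which proves the claim. Symmetrically, $U_\omega^-e^+$ contains a flag antipodal to $e^+$.

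Take $\xi\in U_\beta^-e^+$ antipodal to $e^+$, and write $\xi=ge^-$ with $g\in N$. The flags $gne^-$, $n\in N_\alpha$, lie in the $\ii\alpha$-panel of $\xi$. Since $N^-_{\ii\alpha}\subset U_\beta^-$, they belong to $U_\beta^-e^+$ when $n$ is close to $e$. Their images $gnw_\alpha e^+$ under $\pi_{e^+}$ are distinct. So by Lemma \ref{panel}(2), one of them is antipodal to $\pi_{e^+}(e^-)=w_\alpha e^+$.

It follows that, apart from (3), each requirement on $\bar u$, $u$ or $u'$ defines a non-empty Zariski open subset of the relevant unipotent group. So these requirements can be met simultaneously. They are preserved when $u'$ is conjugated by $A$. Such a conjugation brings $f_3^\downarrow$ arbitrarily close to $e^-$, which gives (3).
\end{proof}

For any $k$, let $S^+=\{t_1,\dots,t_{k+2}\}$, $\T=\{t_1,\dots,t_k\}$, $p=t_{k+1}$ and $q=t_{k+2}$. Give the letter $t_j^{\pm1}$ the position $\iota(t_j^{\pm1})=\pm j$. Put $f_s=f_1$ for $s\in S^+$, $f_{p^{-1}}=f_3$, and $f_s=f_2$ for the other inverse letters. The model for the letter $s'$ as seen from the letter $s$ is
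$$f_{s'|s}=\begin{cases}f_{s'}^\uparrow&\text{if }\iota(s')>\iota(s),\\ f_s&\text{if }s'=s,\\ f_{s'}^\downarrow&\text{if }\iota(s')<\iota(s).\end{cases}$$

\begin{lemma}\label{model}
\begin{enumerate}
\item If $s'\ne s$, then $f_{s'|s}$ is antipodal to $f_s$.
\item Let $s_1,s_2,s_3$ be distinct letters with $s_1,s_2^{-1}\in S^+$ and $\{s_2,s_3\}\ne\{p^{-1},q^{-1}\}$. Let $s$ be the one whose position is in the middle. Then $f_{s_2|s}$ and $f_{s_3|s}$ are antipodal to $f_{s_1|s}$, and $(f_{s_1|s};f_{s_2|s},f_{s_3|s})$ is not aligned.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), by \eqref{feet} it suffices to show that $f_s^\downarrow$ and $f_{s'}^\uparrow$ are antipodal whenever $\iota(s)<\iota(s')$. This is clear if $s'\in S^+$, as $f_1^\uparrow=e^+$. It is also clear if $s$ is an inverse letter other than $p^{-1}$, as $f_2^\downarrow=e^-$. The remaining case is Lemma \ref{shapes}(3).

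In (2) we have $s\neq p^{-1}$, since the only letter below $p^{-1}$ is $q^{-1}$. So, up to the order of its last two entries, the triple is one of
$$(e^+;\eta,ue^-),\qquad(e^+;\eta,\bar ue^+),\qquad(\bar ue^+;\eta,e^+)=\bar u(e^+;\eta,\bar u^{-1}e^+),$$
with $\eta\in N_\beta e^-$. As $N_\beta\subset U_\alpha$, we have $\pi_{e^+}(\eta)=w_\alpha e^+$. The first triple is not aligned because $u\notin U_\alpha$. The other two are not aligned by Lemmas \ref{shapes}(1) and \ref{panel}(2).
\end{proof}

\subsection*{Alignment as a linear condition}
By Tits \cite{Ti}, $G$ has an irreducible representation $V$ whose highest weight $\chi$ is a positive multiple of the fundamental weight of $\alpha$ and whose highest weight space is a line $\br v^+$. We choose an inner product for which the weight spaces are orthogonal. Let $\phi\in V^*$ be the $v^+$-coordinate. For $\eta=ge^-$, the form $\phi_\eta=\phi\circ g^{-1}$ is well defined up to a scalar. Put $W=\wedge^2V$ and
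$$F_{\eta,\eta'}=\phi_\eta\wedge\phi_{\eta'}\in W^*.$$
Up to scalars, $F_{\eta,\eta'}\circ g=F_{g^{-1}\eta,g^{-1}\eta'}$.

Let $\fu^\pm=\bigoplus_{i\ge0}\fg_{\pm(\alpha+i\beta)}$. Since $\fg_{-\omega}v^+=0$ for all simple roots $\omega\ne\alpha$, the top two eigenspaces of $H_0$ on $V$ are $\br v^+$ and $\fu^-v^+$. With $\mathsf B$ denoting the Killing form, we have
\begin{equation}\label{pairing}
\phi(XX'v^+)=\langle\chi,\alpha\rangle\,\mathsf B(X,X')\quad\text{for }X\in\fu^+,\ X'\in\fu^-,
\end{equation}
because $\langle\chi,\beta\rangle=0$. So $X'\mapsto v^+\wedge X'v^+$ is an isomorphism from $\fu^-$ onto the top eigenspace $W_0$ of $H_0$ on $W$. Let $\pr$ be the orthogonal projection onto $W_0$. For $T\ge0$, let $\hat a_T$ be the operator $a_T$ on $W$ divided by its top eigenvalue. Then $\|\hat a_T\|=1$ and $\hat a_T\to\pr$ as $T\to\infty$.

We record the restriction of $F\in W^*$ to $W_0$ by the vector $c(F)\in\fu^+$ defined by
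$$F(v^+\wedge X'v^+)=\mathsf B(c(F),X')\quad\text{for all }X'\in\fu^-.$$
If $l\in N_\beta^-A$, then $c(F\circ l)$ is a positive multiple of $\Ad(l^{-1})c(F)$. For $c\in\fu^+$, write $c=c_0+c_1+c_2$ with $c_0\in\fg_\alpha$, $c_1\in\fg_{\alpha+\beta}$ and $c_2\in\bigoplus_{i\ge2}\fg_{\alpha+i\beta}$.

By \eqref{pairing}, if $\tilde u\in U_\beta$ and $n\in N_\beta$, then $c(F_{\tilde une^-,e^-})$ is a non-zero multiple of the $\fu^+$-component of $\log\tilde u$. In particular,
\begin{equation}\label{seed}
c_0(F_{f_3,e^-})=0\quad\text{and}\quad c_1(F_{f_3,e^-})\neq0.
\end{equation}
The subspace $W_1=v^+\wedge\fg_{-\alpha}v^+$ is $P$-invariant, and $F$ vanishes on it exactly when $c_0(F)=0$. As $2\alpha$ is not a root, the same formula and Lemma \ref{panel}(1) show that, for $\eta,\eta'$ antipodal to $g^+$,
\begin{equation}\label{linear}
(g^+;\eta,\eta')\text{ is aligned}\iff F_{\eta,\eta'}\text{ vanishes on }gW_1.
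\end{equation}

Fix $D>0$ with $\|c_2\|<D\|c_1\|$ for $c=c(F_{f_3,e^-})$. For $\delta>0$, let
$$\K=\{c\in\fu^+-\{0\}:\|c_0\|\le\delta\|c_1\|,\ \|c_2\|\le D\|c_1\|\},$$
and let $\K^\circ$ be defined by the strict inequalities.

\begin{lemma}\label{ift}
Given $r_1>0$, the following holds for all small $\delta$. For each $c\in\K$, there is $X\in\fg_{-\beta}$ with $\|X\|<r_1$ such that $c'=\Ad(\exp(-X))c$ satisfies $c_0'=0$ and $\|c_2'\|<2D\|c_1'\|$.
\end{lemma}
\begin{proof}
Let $c_1\in\fg_{\alpha+\beta}-\{0\}$, and let $\vartheta$ be the Cartan involution. The vectors $c_1$ and $\vartheta c_1$ generate a copy of $\mathfrak{sl}_2(\br)$. The space $\fg_\alpha$ has positive weight for it, since $\langle\alpha,\alpha+\beta\rangle>0$. So $\ad(\vartheta c_1):\fg_\alpha\to\fg_{-\beta}$ is injective, and its adjoint $-\ad c_1:\fg_{-\beta}\to\fg_\alpha$ is surjective. Hence $X\mapsto c_0'$ is a submersion at $X=0$. Now apply the implicit function theorem near the compact set $\{c_0=0,\ \|c_1\|=1,\ \|c_2\|\le D\}$.
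\end{proof}

\subsection*{Choice of the generators}
The generators will have the form
\begin{equation}\label{gens}
s=g_s\,h_s\,g_{s^{-1}}^{-1},\qquad g_s=a_{\iota(s)T}\exp X_s\qquad(s\in S).
\end{equation}
Here $X_s\in\fg_{-\beta}$, and $X_s=0$ for $s\notin\T$. For $s\in S^+$,
$$h_s=\bar u_s\,b\,a_R\,u_s^{-1}\quad\text{and}\quad h_{s^{-1}}=h_s^{-1},$$
where $b\in\exp\fa^+$ and $R\ge0$. The element $\bar u_s\in G$ is close to $\bar u$. The element $u_s\in G$ is close to $u$ if $s\ne p$, and close to $u'$ if $s=p$. We make our choices in the following order. None of them depends on $R$, and the first five do not depend on $k$.

\smallskip
(i) Lemma \ref{model} involves a finite list of configurations of flags, whatever $k$ is. Choose $r_0>0$ such that its conclusions persist when each flag is moved by at most $r_0$.

(ii) Choose $r_1\in(0,r_0)$, $L$ and $T_1$ such that the following holds for $f\in\{f_1,f_2,f_3\}$, all $T\ge T_1$, and all $X,X'\in\fg_{-\beta}$ of norm at most $r_1$. The two elements $\exp(-X)\exp(X')a_{\pm T}$ map $B(f,r_1)$ into $B(f^\uparrow,r_0)$ and $B(f^\downarrow,r_0)$ respectively, with derivative of norm at most $L$. Moreover, $\exp(X)e^+\in B(e^+,r_0)$. The bound $L$ exists because $a_T$ and $a_{-T}$ are linear maps of norm one in exponential coordinates on $N^-e^+$ and $Ne^-$ respectively.

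(iii) Choose $\delta$ as in Lemma \ref{ift}.

(iv) By \eqref{seed}, $c(F_{\eta,\eta'})\in\K^\circ$ for all $(\eta,\eta')$ in a compact neighborhood $\mathcal N$ of $(f_3,e^-)$. Choose $r\in(0,r_1)$ and enlarge $T_1$ so that $B(f_3,r)\times a_{-T}B(f_2,r)\subset\mathcal N$ for all $T\ge T_1$. Put $Q_s=B(f_s,r)$.

(v) Let $s\in S^+$. By (i), the sets $u_s^{-1}B(f_{s'|s^{-1}},r_0)$, $s'\neq s^{-1}$, lie in a fixed compact subset of $N^-e^+$. Likewise the sets $\bar u_s^{-1}B(f_{s'|s},r_0)$, $s'\neq s$, lie in a fixed compact subset of $Ne^-$. So we can choose $b$, with $\beta(\log b)\ge\log2$, so deep in the chamber that the following holds once $\bar u_s,u_s$ are close enough to their models. For all $s\in S$ and $s'\ne s^{-1}$, the element $h_s$ maps $B(f_{s'|s^{-1}},r_0)$ into $Q_s$ with derivative of norm at most $1/(2L)$.

(vi) For $c$ and $c'$ as in Lemma \ref{ift}, we have $\Ad(b^{-1})c'\in\K^\circ$. As $\K$ is compact modulo scaling, there are $X_1,\dots,X_k\in\fg_{-\beta}$ of norm less than $r_1$ such that
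\begin{equation}\label{cover0}
\text{for each $c\in\K$, there is $j\le k$ with }\Ad(\exp(X_j)b)^{-1}c\in\K^\circ .
\end{equation}
Repeating some of them, we may assume that $k\ge(\dim G)^2$. Put $X_{t_j}=X_j$ for $j\le k$.

(vii) Finally, choose $T\ge T_1$, and then small open neighborhoods in which $\bar u_s$ and $u_s$ may vary, so that (v) and the next lemma hold.

\smallskip
Consider the open cone
$$\Oc=\{F\in W^*: c(F)\in\K^\circ,\ \|F-F\circ\pr\|<\|F\circ\pr\|\}.$$

\begin{lemma}[Covering property]\label{cover}
If $T$ is large and $\bar u_s,u_s$ are close enough to their models, then for all $R\ge0$:
\begin{enumerate}
\item for each $F\in\Oc$, there is $t\in\T$ with $F\circ t\in\Oc$;
\item $F_{y,z}\in\Oc$ for all $y\in g_{p^{-1}}Q_{p^{-1}}$ and $z\in g_{q^{-1}}Q_{q^{-1}}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $J_j$ be the operator $\pr\exp(X_j)b$ on $W$. By \eqref{cover0}, each unit vector $F$ in the closure of $\Oc$ satisfies $F\circ J_j\in\Oc$ for some $j$. By compactness, the same is true for any operators close enough to $J_1,\dots,J_k$. Up to a positive scalar, $t_j$ acts on $W$ as
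$$\hat a_{jT}\exp(X_j)\,\bar u_{t_j}\,b\,\hat a_R\,u_{t_j}^{-1}\,\hat a_{jT}.$$
As $T\to\infty$, $\bar u_{t_j}\to\bar u$ and $u_{t_j}\to u$, this converges to $J_j$ uniformly in $R$. Indeed, $\|\hat a_R\|=1$, the operator $\pr$ commutes with $\exp X_j$ and $b$, and
$$\pr\bar u=u^{-1}\pr=\hat a_R\pr=\pr .$$
This proves (1). In (2), by (iv), $F_{y,z}$ is proportional to $F_{\eta,\eta'}\circ\hat a_{(k+1)T}$ with $(\eta,\eta')\in\mathcal N$. This converges to $F_{\eta,\eta'}\circ\pr\in\Oc$ uniformly on the compact set $\mathcal N$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{open}.}
By \eqref{gens}, as $\bar u_{t_j}$ and $u_{t_j}$ vary, $t_j$ ranges over a set $\V_ja_R\V_j'$, where $\V_j$ and $\V_j'$ are open and independent of $R$.

\noindent\textbf{Step 1: the Anosov property and (J1).} By (ii), for $s'\ne s$,
\begin{equation}\label{view}
g_s^{-1}g_{s'}Q_{s'}\subset B(f_{s'|s},r_0),
\end{equation}
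and the derivative of $g_s^{-1}g_{s'}$ on $Q_{s'}$ has norm at most $L$. Since $g_s^{-1}sg_{s'}=h_s\,g_{s^{-1}}^{-1}g_{s'}$, (v) shows that Lemma \ref{pp} applies. So the $t_j$ form a basis of a free Anosov group $\Ga$, and limit points beginning with $s$ lie in $g_sQ_s$. Condition (J1) now follows from \eqref{view}, Lemma \ref{model}(2) and (i). By Lemma \ref{zd}, after shrinking the open sets and taking $R$ large, $\T$ generates a Zariski dense subgroup. The semigroup of $\T$-words has the same Zariski closure, so Lemma \ref{match} applies.

\noindent\textbf{Step 2: solving the alignment equation.} For $x\in\Sigma$, let $x_{|n}$ be its prefix of length $n$. Let $y,z\in\La$ begin with $p^{-1},q^{-1}$. We claim that if $F_{y,z}\circ x_{|n}\in\Oc$ for all large $n$, then $(x;y,z)$ is aligned.

By Lemma \ref{ift}, there are $X^{(n)}\in\fg_{-\beta}$ of norm less than $r_1$ such that $F_{y,z}$ vanishes on $x_{|n}\exp(X^{(n)})W_1$. The flags $\exp(X)e^+$ with $X\in\fg_{-\beta}$ and $\|X\|\le r_1$ are fixed by the flow $a_T$ and lie in $B(e^+,r_0)$. By (i), they form a compact set antipodal to $g_sQ_s$ for every $s\in\T^{-1}$. These sets $g_sQ_s$ contain all limit points of $x_{|n}^{-1}$. So $x_{|n}\exp(X^{(n)})e^+\to x$ by Lemma \ref{ns}, and the claim follows from \eqref{linear}.

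Put $t=t_1$, $y_*=p^{-1}t^{-\infty}$ and $z_*=q^{-1}t^{-\infty}$. By Lemma \ref{cover}, there is $x_*\in\Sigma$ with $F_{y_*,z_*}\circ x_{*|m}\in\Oc$ for all $m$. For fixed $m$, we also have $F_{y,z}\circ x_{*|m}\in\Oc$ when $(y,z)$ is close to $(y_*,z_*)$. We can then continue the word $x_{*|m}$ using Lemma \ref{cover}(1). Therefore:
\begin{equation}\label{tune}
\begin{gathered}
\text{if $y^{(n)}\to y_*$ and $z^{(n)}\to z_*$ in $\La$, there are $x^{(n)}\to x_*$ in $\Sigma$}\\
\text{such that $(x^{(n)};y^{(n)},z^{(n)})$ is aligned for all large $n$.}
\end{gathered}
\end{equation}

\noindent\textbf{Step 3: (J2).} Let $d_i=[x_i,y_i,v_i]$ be basic points. Fix $m\ge1$ and let $\su_i$ be the prefix of $x_i$ of length $m$. Apply Lemma \ref{match} with $\xi_1=px_*$, $\xi_2=qx_*$, $\varepsilon=1/m$ and
$$v=v_2-v_1+\sigma(p,x_*)-\sigma(q,x_*).$$
With the resulting words $\sw_i$, put $\ga_1=\su_1t^n\sw_1t^np$ and $\ga_2=\su_2t^n\sw_2t^nq$. As $n\to\infty$, we have $\ga_1^{-1}y_1\to y_*$ and $\ga_2^{-1}y_2\to z_*$. Let $x=x^{(n)}$ be given by \eqref{tune} for these two sequences. By Lemma \ref{panel}(3), for large $n$,
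\begin{align*}
\ga_2\ga_1^{-1}[\ga_1x,y_1,v_1]&=\ga_2[x,\ga_1^{-1}y_1,v_1-\sigma(\ga_1,x)]\\
&=\ga_2[x,\ga_2^{-1}y_2,v_1-\sigma(\ga_1,x)]\\
&=[\ga_2x,y_2,v_1+\sigma(\ga_2,x)-\sigma(\ga_1,x)].
\end{align*}
For large $n$, the last coordinate is within $1/m$ of $v_2$. Also $\ga_2x$ agrees with $x_2$ in its first $m$ letters. Choosing one such $n$ for each $m$ and letting $m\to\infty$ proves (J2). \qed

\section{Junctions in type $A_2$}
By Theorems \ref{crit} and \ref{open}, the following completes the proof of Theorem \ref{main}.

\begin{theorem}\label{a2}
If the restricted root system of $G$ is of type $A_2$, then $G$ contains a Zariski dense free Anosov group with a junction.
\end{theorem}

The group $G$ contains a split subgroup $G'\simeq\SL_3(\br)$ with $A<G'$ and the same roots \cite{BT}. We identify $\F'=G'e^+$ with the space of pointed lines in the real projective plane. Choose $\alpha$ so that the flags of $\F'$ in a common $\alpha$-panel are those with the same point. Three pairwise antipodal flags of $\F'$ are then aligned if and only if their points are collinear. The root space $\fg'_\alpha$ of $G'$ is a line. The group $M'=M\cap G'$ is abelian and contains an involution $m_0$ acting on $\fg_\alpha'$ by $-1$.

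\subsection*{Choice of the generators}
Let $S^+=\T\sqcup\{p,q\}\sqcup\mathsf I$, where $\T=\{t_1,\dots,t_k\}$, and where $k-2$ and $\#\mathsf I$ are at least $(\dim G)^2$. The letters of $\mathsf I$ serve only to make the group Zariski dense in $G$.

For $s\in S-\mathsf I^{\pm1}$, choose pairwise antipodal flags $f_s\in\F'$ such that the points of $f_{t_1},f_{p^{-1}},f_{q^{-1}}$ are collinear and no other three points are. For $s\in\mathsf I^{\pm1}$, choose $f_s\in\F$ generically. Then all the flags are pairwise antipodal, and $(f_{s_1};f_{s_2},f_s)$ is not aligned when $s\in\mathsf I^{\pm1}$ and $s_1,s_2\notin\mathsf I^{\pm1}$ are distinct.

Fix $H\in\inte\fa^+$. For $i=1,2$, choose $\varphi_i\in G'$ with $\varphi_i^\pm=f_{t_i^{\pm1}}$ and $\sigma(\varphi_i,e^+)=0$. Put
$$t_i=\varphi_i\hat t_i\varphi_i^{-1},\qquad\hat t_1=\exp(RH),\qquad\hat t_2=m_0\exp(\sqrt2RH).$$
For the other $s\in S^+$, put $s=\psi_s\exp(RH)\psi_s'^{-1}$, where $\psi_se^+=f_s$ and $\psi_s'e^-=f_{s^{-1}}$. We take $\psi_s,\psi_s'\in G'$ unless $s\in\mathsf I$. Apply Lemma \ref{zd} in $G'$ to $t_3,\dots,t_k$, and in $G$ to the letters of $\mathsf I$. After a small change in the data for these letters, we may assume for large $R$ that $\T$ generates a Zariski dense subgroup of $G'$ and $\mathsf I$ generates a Zariski dense subgroup of $G$.

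As $R\to\infty$, we have $p^{-1}\varphi_1^-\to f_{p^{-1}}$ and $q^{-1}\varphi_2^-\to f_{q^{-1}}$. So we can multiply $p$ on the right by an element of $G'$ tending to $e$, and make the points of $\varphi_1^+$, $p^{-1}\varphi_1^-$, $q^{-1}\varphi_2^-$ exactly collinear. For large $R$, Lemma \ref{pp} applies with $g_s=e$ and arbitrarily small balls $Q_s$ centered at $f_s$. We thus obtain a Zariski dense free Anosov group $\Ga$ that satisfies (J1) and the hypothesis of Lemma \ref{match}. Moreover $\La'\subset\F'$, and, with $x_*=t_1^\infty$,
\begin{equation}\label{exact}
(x_*;\,p^{-1}t_1^{-\infty},\,q^{-1}t_2^{-\infty})\ \text{ is aligned.}
\end{equation}

\subsection*{Crossing the junction}
For $y\in\La'-\{t_i^\infty\}$, there is a unique $X_i(y)\in\fg_\alpha'$ with $y\in\varphi_i\exp(X_i(y))U_\alpha e^-$. It is continuous in $y$, it vanishes exactly when $(t_i^\infty;y,t_i^{-\infty})$ is aligned, and
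\begin{equation}\label{coord}
[t_i^\infty,y,v]=\varphi_i\exp(X_i(y))\exp(v)\,w_\alpha NM .
\end{equation}

\begin{lemma}\label{cross}
There is a continuous map $\ell:(\fg_\alpha'-\{0\})^2\to\fa$ with the following property. If $X_1(y)$ and $X_2(z)$ are non-zero, then there are integers $n_j,m_j\to\infty$ such that, for any sequence $v_j\to v$ in $\fa$,
$$t_2^{m_j}qp^{-1}t_1^{-n_j}[t_1^{n_j}px_*,y,v_j]\to[t_2^\infty,z,v+\ell(X_1(y),X_2(z))].$$
\end{lemma}
\begin{proof}
Write $px_*=\varphi_1\nu_1e^+$ and $qx_*=\varphi_2\nu_2e^+$ with $\nu_i\in N^-\cap G'$. By \eqref{exact} and Lemma \ref{panel}(1),
\begin{equation}\label{frames}
p^{-1}\varphi_1\nu_1\in q^{-1}\varphi_2\nu_2\,h\,U_\alpha\quad\text{for some }h\in M'A.
\end{equation}
Given non-zero $X,X'\in\fg_\alpha'$, there is a unique $b\in\{e,m_0\}\exp(\br H)$ with $\Ad(bh)X=X'$. Let $\ell(X,X')$ be the logarithm of the $A$-component of $bh$.

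Take $X=X_1(y)$ and $X'=X_2(z)$. Since $\sqrt2$ is irrational, there are $n_j,m_j\to\infty$, with $m_j$ of the appropriate parity, such that $\hat t_2^{m_j}\hat t_1^{-n_j}\to b$. The elements $\nu_{1,j}=\hat t_1^{n_j}\nu_1\hat t_1^{-n_j}$ and $\nu_{2,j}=\hat t_2^{m_j}\nu_2\hat t_2^{-m_j}$ tend to $e$. As $t_1^{n_j}px_*=\varphi_1\nu_{1,j}e^+$, we have
$$[t_1^{n_j}px_*,y,v_j]=\varphi_1\nu_{1,j}\exp(X^{(j)})\exp(v_j')\,w_\alpha NM$$
with $X^{(j)}\to X$ in $\fg_\alpha'$ and $v_j'\to v$. Apply $t_2^{m_j}qp^{-1}t_1^{-n_j}$. By \eqref{frames}, and since $U_\alpha$ is normal in $P_\alpha$, the result is
$$\varphi_2\nu_{2,j}\,\hat t_2^{m_j}h\hat t_1^{-n_j}\exp(X^{(j)})\exp(v_j')\,w_\alpha NM .$$
This tends to $\varphi_2\exp(X')\exp(v+\ell(X,X'))w_\alpha NM$, which is the required limit by \eqref{coord}.
\end{proof}

\noindent{\bf Proof of Theorem \ref{a2}.}
It remains to check (J2). Let $d_i=[x_i,y_i,v_i]$ be basic points. Fix $m\ge1$, and let $\su_i$ be the prefix of $x_i$ of length $m$. For $\T$-words $\sw_i$ to be chosen, put
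$$\ga_1=\su_1t_1^n\sw_1t_1^nt_2,\qquad\ga_2=\su_2t_1^n\sw_2t_1^n .$$
As $n\to\infty$, we have $\ga_1^{-1}y_1\to t_2^{-1}t_1^{-\infty}$ and $\ga_2^{-1}y_2\to t_1^{-\infty}$. By (J1), both $X_1(t_2^{-1}t_1^{-\infty})$ and $X_2(t_1^{-\infty})$ are non-zero. Hence
$$\ell_n=\ell\big(X_1(\ga_1^{-1}y_1),X_2(\ga_2^{-1}y_2)\big)$$
is defined for large $n$, and it converges to a limit independent of the $\sw_i$. By Lemma \ref{match} with $t=t_1$, $\xi_1=t_2t_1^\infty$ and $\xi_2=t_2^\infty$, we can choose the $\sw_i$, and then $n$, so that
$$v'=v_1-\sigma(\ga_1,t_1^\infty)+\ell_n+\sigma(\ga_2,t_2^\infty)$$
is within $1/m$ of $v_2$. Now apply Lemma \ref{cross} with $y=\ga_1^{-1}y_1$ and $z=\ga_2^{-1}y_2$. Together with Lemma \ref{panel}(3), it gives
$$(\ga_2t_2^{m_j})\,qp^{-1}(\ga_1t_1^{n_j})^{-1}[\ga_1t_1^{n_j}px_*,y_1,v_1]\to[\ga_2t_2^\infty,y_2,v']\quad\text{as }j\to\infty .$$
The limit on the right tends to $d_2$ as $m\to\infty$. Choosing a large enough $j$ for each $m$ proves (J2). \qed

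\end{document}
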